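\documentclass[12pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{On the Undecidability of $\mu$-Synthesis and Robust $H_\infty$ Control of Matrix Segments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\mu$-synthesis problem of robust control asks whether some linear time-invariant controller, of any order, makes the structured singular value of the closed loop less than one at every frequency. The problem is known to be NP-hard. We show that it is undecidable. This holds for stable plants of a fixed size whose uncertainty consists of one repeated complex scalar and one $2\times 2$ complex block, a structure for which $\mu$ equals its convex upper bound. It follows that the order of the required controller has no computable bound. With the same construction we prove that no algorithm decides whether a discrete-time plant, whose state matrix is an unknown point of a given line segment, admits a controller that guarantees stability and an $H_\infty$ norm less than one.
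\end{abstract}

\section{Introduction}

Let $\mathbf\Delta$ be a block structure, that is, the space of complex block diagonal matrices with prescribed block sizes in which certain designated blocks are multiples of the identity. The structured singular value $\mu(M)$ of a square matrix $M$ is the reciprocal of the least norm of a $\Delta\in\mathbf\Delta$ that makes $I-\Delta M$ singular, and is zero if there is none. Thus $\mu(M)<1$ exactly when $I-\Delta M$ is nonsingular for all $\Delta\in\mathbf\Delta$ with $\|\Delta\|\le1$. Write $\DD$ for the closed unit disc, $\TT$ for the unit circle, and $\cR$ for the ring of real rational functions of $z$ with no pole in $\DD$. This paper is about the $\mu$-SYNTHESIS problem: given $\mathbf\Delta$ and matrices $P_1,P_2,P_3$ over $\mathbb Q[z]$, decide whether there is a matrix $Q$ over $\cR$ with
\begin{equation}\label{musyn}
\mu\big(P_1(z)+P_2(z)Q(z)P_3(z)\big)<1\quad\mbox{for all } z\in\TT .
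\end{equation}
Here $z$ is the unit delay in discrete time, and $z=(1-s)/(1+s)$ in continuous time. This is the special case of the usual design problem in which the plant is stable and the control does not affect the nominal measurement, so that the stabilizing controllers are the stable ones.

The structured singular value goes back to \cite{D82}, \cite{S82}, and the search for a solution of the synthesis problem is nearly as old (see \cite{D85}, \cite{PD93}, \cite{Y12}). With one full block it is the $H_\infty$ problem, which has a complete solution \cite{DGKF89}. For other structures there are the $D$--$K$ iteration, which need not find a solution when one exists; an operator-theoretic criterion involving an unbounded nonconvex search \cite{BFT91}; explicit answers in some $2\times2$ cases \cite{AY00}, \cite{Y12}; and a convex parametrization for rank-one uncertainty \cite{RM94}. The strongest lower bound known to us is NP-hardness \cite{TO98}. As far as we know, it has remained open whether any algorithm solves the problem.

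Our main result is that none does. It suffices to consider the structures
\begin{equation}\label{structure}
\mathbf\Delta_r=\{\diag(\delta I_r,\Delta_0):\ \delta\in\mathbb C,\ \Delta_0\in\mathbb C^{2\times2}\},
\end{equation}
which describe robust performance in the presence of one uncertain complex parameter.

The situation is different when the order of the controller is prescribed. The question is then a sentence of the first-order theory of the reals and is decidable \cite{T51}. The recent hardness results for static output feedback \cite{L26}, \cite{ACNT26}, \cite{Liu26} concern decidable problems of this kind. For controllers of unrestricted order, Blondel and Gevers \cite{BG93} showed that simultaneous stabilizability of three plants cannot be expressed by finitely many rational operations and sign tests, which does not exclude an algorithm. Undecidability is known for various analysis questions about switched and nonlinear systems \cite{BT00}, \cite{K26}, \cite{SLL26}. In our case both plant and controller are linear, time-invariant and finite-dimensional, and any proposed controller can be checked.

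Our second result concerns real uncertainty. We show that robust $H_\infty$ synthesis is undecidable for a discrete-time plant whose state matrix ranges over a matrix polytope with two vertices.

The method comes from the proof by Gurvits and Olshevsky \cite{GO09} that stability of a matrix polytope is NP-hard. They write a polynomial as a Schur complement, which turns a condition on its values into the nonsingularity of a whole family of matrices, and they observe that Valiant's theorem \cite{V79} permits this for every polynomial. We apply this device to the controller as well as to the uncertainty. The difficulty is that a determinantal representation repeats its variables, whereas a controller is a full matrix that occurs once. We let the controller choose a tolerance, and force it to contain copies that are accurate to that tolerance. The switching result of \cite{GO09} rests on a semidefinite form whose kernel decides the outcome. A form of this kind, with a moving kernel, allows us to encode differential inequalities. We also use three classical ideas: the link between typically real functions and functions of positive real part \cite{R32}, the multipliers of the S-procedure, and the detection of integers by trigonometric functions \cite{R68}.

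The results concern the exact threshold in Eq. (\ref{musyn}). They do not rule out approximation of the optimal value of $\mu$, or exact solutions for special classes of plants. They do account for the absence of a general criterion like the Pick matrix or the Riccati equations of $H_\infty$ theory, since no effectively checkable condition can be both necessary and sufficient.

\section{Undecidability of $\mu$-Synthesis}\label{musection}

In this section we reduce Hilbert's tenth problem to $\mu$-SYNTHESIS. That problem asks whether a polynomial with integer coefficients has an integer zero. It is undecidable, even for a suitable fixed degree and number of variables \cite{M93}.

\begin{theorem}\label{main}
$\mu$-SYNTHESIS is undecidable, even for the structures $\mathbf\Delta_r$ of Eq. (\ref{structure}).
\end{theorem}

The proof passes through three intermediate problems. A reduction always means a computable map on instances that preserves the answer. We use the spectral norm, and put $\|Q\|_\infty=\max_{\TT}\|Q(z)\|$ and $\re H=(H+H^*)/2$. For a complex symmetric matrix, $\re H$ is the entrywise real part. Note that $\|I-H\|<1$ implies $\re H\succ0$.

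An instance of the MULTI-MODEL problem is a list $(A_j,B_j,C_j,D_j)$, $0\le j\le m$, with $m\ge1$. The $A_j$ are constant rational $2\times2$ matrices, and $B_j,C_j,D_j$ are matrices over $\mathbb Q[z]$ of sizes $2\times q$, $q\times2$, $q\times q$. A solution is a $Q\in\cR^{q\times q}$ such that, on $\TT$ and for every $j$, the matrix $I-D_jQ$ is nonsingular and
\begin{equation}\label{spec}
\|A_j+B_jQ(I-D_jQ)^{-1}C_j\|<1 .
\end{equation}
We call an instance \emph{shrinkable} if it has either no solution, or solutions with $\|Q\|_\infty$ arbitrarily small.

\begin{lemma}\label{multi-mu}
MULTI-MODEL, restricted to shrinkable instances, reduces to $\mu$-SYNTHESIS with the structures $\mathbf\Delta_r$.
\end{lemma}

\begin{IEEEproof}

\noindent{\bf 1.} We place the models at roots of unity. Put $n=2^m$, $\pi_0=\delta-1$, and $\pi_j=\delta^{2^{j-1}}+1$ for $1\le j\le m$. These polynomials are pairwise coprime and their product is $\delta^n-1$. By the Chinese remainder theorem, we can compute $\ell_j\in\mathbb Q[\delta]$ congruent to $1$ modulo $\pi_j^2$, and to $0$ modulo $\delta$ and modulo $\pi_k^2$ for $k\ne j$. Set $A=\sum_j\ell_jA_j$, and define $B,C,D$ in the same way. At a root of $\pi_j$ these four matrices equal the $j$th model and have zero derivative in $\delta$. Compute an integer $\Lambda>\max_{\DD}\|A''(\delta)\|$, and put
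\[
a(\delta)=\Big(\frac{1+\delta^n}{2}\Big)^{4\Lambda},\qquad S(z,\delta)=A+BQ(I-DQ)^{-1}C .
\]
We claim that the instance has a solution if and only if some $Q\in\cR^{q\times q}$ satisfies
\begin{equation}\label{robust}
\det(I-DQ)\ne0,\quad \|aS\|<1\qquad\mbox{for all }(z,\delta)\in\TT\times\DD .
\end{equation}

Evaluating Eq. (\ref{robust}) at a root of $\pi_j$ gives Eq. (\ref{spec}). Conversely, if there is a solution, take one so small that $\|DQ\|<1$ and $\|\partial_\delta^2S\|\le\Lambda$ on $\TT\times\DD$. Each $\delta\in\TT$ has the form $\delta_*\exp(\ii\varphi)$ with $\delta_*^n=1$ and $|\varphi|\le\pi/n$. Since $\|S(z,\delta_*)\|<1$ and $\partial_\delta S(z,\delta_*)=0$, Taylor's formula along the chord from $\delta_*$ to $\delta$ gives $\|S(z,\delta)\|<1+\Lambda\varphi^2/2$. Also $\cos u\le\exp(-u^2/2)$ for $|u|\le\pi/2$, so
\[
|a(\delta)|=\cos(n\varphi/2)^{4\Lambda}\le\exp(-\Lambda\varphi^2/2).
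\]
Hence $\|aS\|<1$ for $\delta\in\TT$, and the maximum principle extends this to $\delta\in\DD$.

\noindent{\bf 2.} We now express Eq. (\ref{robust}) by one determinant. Expand
\[
\Pi=\begin{pmatrix}aA&aB\\ C&D\end{pmatrix}=\sum_{k=1}^h\delta^k\Pi_k(z).
\]
Let $Z$ be the matrix with $h\times h$ blocks of size $q+2$ that has identity blocks just below the diagonal and zeros elsewhere. Put $r=h(q+2)$, $\Gamma=(\Pi_1,\ldots,\Pi_h)$ and $\Gamma_0=(I,0,\ldots,0)^T$. Then $\det(I-\delta Z)=1$ and $\delta\,\Gamma(I-\delta Z)^{-1}\Gamma_0=\Pi$. Define $P_1,P_2,P_3$ by partitioning one matrix in two ways,
\[
P=\begin{pmatrix}Z&\Gamma_0\\ \Gamma&0\end{pmatrix}=\begin{pmatrix}P_1&P_2\\ P_3&0\end{pmatrix},
\]
where $P_1$ has size $r+2$. For $\Delta=\diag(\delta I_r,\Delta_0)$, we compute $\det(I-\diag(\Delta,Q)P)$ by a Schur complement in each partition and obtain
\begin{align*}
\det\big(I-\Delta(P_1+P_2QP_3)\big)&=\det\big(I-\diag(\Delta_0,Q)\,\Pi\big)\\
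&=\det(I-DQ)\,\det(I-\Delta_0\,aS).
\end{align*}
The last equality assumes that $I-DQ$ is nonsingular. For $\Delta_0=0$ the determinant equals $\det(I-DQ)$ in any case. Finally, $I-\Delta_0aS$ is nonsingular for all $\|\Delta_0\|\le1$ exactly when $\|aS\|<1$. So Eqs. (\ref{musyn}) and (\ref{robust}) are equivalent.
\end{IEEEproof}

An instance of the POSITIVITY problem is a finite list of $2\times2$ matrices $H_j$ over $\mathbb Q[z,g_1,\ldots,g_n]$. A solution is a vector $g\in\cR^n$ with $\re H_j(z,g(z))\succ0$ for all $z\in\TT$ and all $j$. Scalar conditions are included, as multiples of $I$. In this problem an unknown may occur any number of times.

\begin{lemma}\label{pos-multi}
POSITIVITY reduces to MULTI-MODEL, and the instances produced are shrinkable.
\end{lemma}

\begin{IEEEproof}

\noindent{\bf 1.} We first make the conditions homogeneous. Let $d\ge1$ bound the degrees of the $H_j$ in $g$. Take new unknowns $y=(\lambda,\gamma_1,\ldots,\gamma_n,\rho,\sigma)$, and put $\kappa=\lambda^d$ and $\hat H_j=\kappa H_j(z,\gamma/\lambda)$. Let $\mathcal G$ be the list of polynomial matrices
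\[
\lambda I,\qquad \begin{pmatrix}\rho&\kappa\\-\kappa&\rho\end{pmatrix},\qquad
\begin{pmatrix}\sigma&2\rho\hat h\\0&\sigma\end{pmatrix},\qquad \kappa\hat H_j-4\sigma I,
\]
where $\hat h$ runs over the entries of all the $\hat H_j$. Each $G\in\mathcal G$ vanishes at $y=0$. The list has two properties.

(a) \emph{If $y$ has entries in $\cR$ and $\re G(z,y)\succ0$ on $\TT$ for all $G\in\mathcal G$, then the POSITIVITY instance has a solution.} Indeed, $\re\lambda>0$ on $\TT$ and hence on $\DD$, so $g=\gamma/\lambda\in\cR^n$. On $\TT$ the second and third kinds of condition give $|\im\kappa|<|\rho|$ and $\|\rho\hat H_j\|<2\re\sigma$. Thus $\|(\bar\kappa-\kappa)\hat H_j\|<4\re\sigma$, and
\[
|\kappa|^2\re H_j=\re(\bar\kappa\hat H_j)\succ\re(\kappa\hat H_j-4\sigma I)\succ0 .
\]

(b) \emph{If the POSITIVITY instance has a solution $g$, then there are arbitrarily small $y$ over $\cR$ with $\|I-G(z,y)\|<1$ on $\TT$ for all $G\in\mathcal G$.} Take $\lambda=1$, $\gamma=g$, a small positive constant $\sigma$, and then a sufficiently small positive constant $\rho$. This makes every $\re G$ positive definite. Replacing $y$ by $(\epsilon\lambda,\epsilon\gamma,\epsilon^d\rho,\epsilon^{2d}\sigma)$ multiplies each $G$ by a positive power $u$ of $\epsilon$. Since $(I-uG)^*(I-uG)=I-2u\re G+u^2G^*G$, every small $\epsilon>0$ will do.

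\noindent{\bf 2.} Next we write the polynomials as Schur complements. Add one more unknown $e$, the tolerance. Each entry of each $G-eI$ is a sum of terms, and each term is a polynomial $b(z)$ times a product of $l\ge1$ unknowns. To each term we assign its own chain of $l$ consecutive indices, labelled by those unknowns. To each unknown we also assign a separate chain of length one, called its representative. Let $N$ be the total number of indices.

Let $Y$ be the $N\times N$ diagonal matrix of labels. Let $D$ have $D_{i,i+1}=1$ when $i,i+1$ are in the same chain, and zeros elsewhere. For a term in entry $(k,k')$ of $G-eI$, put $b(z)$ in row $k$ of a $2\times N$ matrix $B_G$, at the first index of its chain. Put $1$ in column $k'$ of an $N\times2$ matrix $C_G$, at the last index of its chain. All other entries are zero. Since $DY$ is nilpotent, summing the Neumann series gives
\begin{equation}\label{lft}
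B_GY(I-DY)^{-1}C_G=G(z,y)-eI .
\end{equation}
Compute an integer $\beta\ge1$ that bounds every $\|B_G\|_\infty\|C_G\|$, and set $c=1/(24N^3\beta)$.

\noindent{\bf 3.} We define the MULTI-MODEL instance. Let $q=N+2$, and denote the standard basis of $\mathbb R^q$ by $a_1,a_2,f_1,\ldots,f_N$. Write $E$ and $X$ for the diagonal blocks of $Q$ of sizes $2$ and $N$. Let $f$ be the vector $f_i$ that belongs to the representative of $e$. The \emph{test pairs} $(v,u)$ are the pairs $(f_i,f_k)$ with $i\ne k$, together with the pairs $(f_i-f_k,f_i+f_k)$ where $i\ne k$ have the same label. For a test pair and signs $s,s'\in\{1,-1\}$, put
\[
W_{s,s'}=[\,a_1+sv,\ a_2\,]^T\,Q\,[\,a_1,\ a_2+s'u\,].
\]
We require, for all indices, test pairs and signs,
\begin{align}
|X_{ii}|&<1,\label{s1}\\
\|I-W_{s,s'}\|&<1,\label{s2}\\
|1-(cf+sa_k)^TQ(f-sa_k)|&<1\qquad(k=1,2),\label{s3}\\
\|I-B_GX(I-DX)^{-1}C_G\|&<1\qquad(G\in\mathcal G).\label{s4}
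\end{align}
After scalars are padded with zeros, these have the form of Eq. (\ref{spec}). The first three have $D_j=0$. The last has $D_j=\diag(0,D)$, for which the lower right block of $Q(I-D_jQ)^{-1}$ is $X(I-DX)^{-1}$.

\noindent{\bf 4.} Suppose that the POSITIVITY instance has a solution. Take a small $y$ from (b), and then a positive constant $e$ so small that $\|I-(G-eI)\|<1$ on $\TT$ for all $G$. Put $Q=\diag(\frac{ce}{2}I_2,Y)$. Every test pair has $v^TQu=0$, so $W_{s,s'}=\frac{ce}{2}I$. The left side of Eq. (\ref{s3}) is $1-\frac{ce}2$, Eq. (\ref{s1}) holds by smallness, and Eq. (\ref{s4}) follows from Eq. (\ref{lft}). We obtain solutions of arbitrarily small norm.

\noindent{\bf 5.} Conversely, let $Q$ be any solution. Give each unknown the value of the diagonal entry of $X$ at its representative. This defines $y$, $e$ and $Y$ over $\cR$. Fix $z\in\TT$.

By Eq. (\ref{s2}), each $\re W_{s,s'}$ is positive definite. Moreover,
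\[
\sum_{s,s'}W_{s,s'}=4E,\qquad \sum_{s,s'}ss'\,W_{s,s'}=\begin{pmatrix}0&4v^TQu\\0&0\end{pmatrix}.
\]
The Hermitian part of the second sum has norm $2|v^TQu|$ and lies between $-4\re E$ and $4\re E$. Hence $|v^TQu|\le2\eta$ for every test pair, where $\eta=\tr\re E>0$. The off-diagonal entries of $X$ therefore have modulus at most $2\eta$, and two diagonal entries with the same label differ by at most $6\eta$. Averaging over the two signs in Eq. (\ref{s3}) gives $\re E_{kk}<c\re e$, so $\eta<2c\re e$. Consequently
\[
\|X-Y\|\le6N\eta<\frac{\re e}{2N^2\beta}\le\frac1{2N},
\]
where the last inequality uses Eq. (\ref{s1}).

The matrices $DY$ and $YD$ are nilpotent contractions, so $I-DY$ and $I-YD$ have inverses of norm at most $N$. It follows that $\|(I-XD)^{-1}\|\le2N$. The identity
\[
X(I-DX)^{-1}-Y(I-DY)^{-1}=(I-XD)^{-1}(X-Y)(I-DY)^{-1}
\]
now shows that $B_GX(I-DX)^{-1}C_G$ differs from $G(z,y)-eI$ by less than $\re e$ in norm. The former has positive definite Hermitian part by Eq. (\ref{s4}). Thus $\re G(z,y)\succ0$, and (a) gives a solution of the POSITIVITY instance. Together with Step 4, this also proves shrinkability.
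\end{IEEEproof}

An instance of the CURVE problem is a finite list of polynomials $U_j,V_j\in\mathbb Q[x_1,\ldots,x_n]$ and intervals $[\alpha_j,\beta_j]\subseteq[0,1]$ with rational endpoints. We allow $U_j=0$ and $\alpha_j=\beta_j$. A solution is a $C^1$ curve $x:[0,1]\to\mathbb R^n$ such that, for every $j$,
\begin{equation}\label{curve}
\frac{d}{dt}U_j(x(t))<V_j(x(t))\qquad\mbox{for all }t\in[\alpha_j,\beta_j].
\end{equation}
The next lemma is the central step. It obtains inequalities on derivatives from conditions imposed one frequency at a time.

\begin{lemma}\label{curve-pos}
CURVE reduces to POSITIVITY.
\end{lemma}

\begin{IEEEproof}

\noindent{\bf 1.} We may assume that every $U_j$ and $V_j$ is $x_1$ times a polynomial in the other coordinates. To arrange this, add two coordinates $\rho,\eta$, require $0<\rho$ and $\pm\rho'<\rho\eta$ on $[0,1]$, and replace Eq. (\ref{curve}) by the two inequalities
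\[
(\rho U_j)'<\rho\,(V_j\pm\eta U_j).
\]
These imply $\rho U_j'<\rho V_j-\rho\eta|U_j|-\rho'U_j\le\rho V_j$. Conversely, an old solution gives a new one with $\rho=1$ and $\eta$ a small positive constant. We rename $\rho$ as $x_1$.

\noindent{\bf 2.} Every $F\in\cR$ has a unique expression $F=c_0+c_1z+(1-z^2)G$ with $c_0,c_1\in\mathbb R$ and $G\in\cR$. Define a linear map by $\cJ F=c_1-2zG$, and apply it to matrices entry by entry. On $\TT$ we have $1-z^2=-2\ii z\im z$, and therefore
\begin{equation}\label{typical}
\im F(z)=\im z\cdot\re\cJ F(z).
\end{equation}
We need two consequences.

(a) \emph{If $\re\cJ F>0$ on $\TT$, then $F'>0$ on $(-1,1)$.} The harmonic function $\im F$ is positive on the open upper semicircle and zero on $[-1,1]$, so it is positive in the open upper half-disc. At $\tau\in(-1,1)$, write $F(\tau+\zeta)=F(\tau)+b\zeta^k+\cdots$ with $b\ne0$ real. Positivity for all small $\zeta$ with $0<\arg\zeta<\pi$ forces $k=1$ and $b>0$.

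(b) \emph{Let $F_1,\ldots,F_l$ be real polynomials, with scalar or symmetric matrix values, such that $F_j'\succ0$ on $[-2,2]$. Then there is a real polynomial $t(z)$ with $t(\pm1)=\pm2$ such that $\re\cJ(F_j\circ t)\succ0$ on $\TT$ for all $j$.} Choose $\kappa>0$ so that $\re F_j'\succ0$ on the rectangle $|\re\zeta|\le2$, $|\im\zeta|\le\kappa$. For $0<b<1$, the function $2\artanh(bz)/\artanh b$ is odd and analytic near $\DD$, with nonnegative Taylor coefficients. On $\DD$ its derivative has positive real part, and its imaginary part has modulus at most $\pi/(2\artanh b)$. Take $b$ close to $1$, and let $t$ be a long Taylor sum, normalized by $t(1)=2$. Then $t$ maps $\DD$ into the rectangle, and $\re t'>0$ on $\DD$.

For a real polynomial $F$, put $\langle F\rangle(\zeta)=\int_0^1\re F'(\re\zeta+\ii u\im\zeta)\,du$, so that $\im F(\zeta)=\im\zeta\cdot\langle F\rangle(\zeta)$. By Eq. (\ref{typical}), and by continuity at $z=\pm1$,
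\[
\re\cJ(F_j\circ t)(z)=\langle t\rangle(z)\,\langle F_j\rangle(t(z))\succ0\qquad(z\in\TT).
\]

\noindent{\bf 3.} We define the POSITIVITY instance. Put $v(\theta)=(1,-\theta)^T$ and
\[
\Phi_j(t,x)=\begin{pmatrix}t^3+tV_j-U_j&(3t^2+V_j)/2\\(3t^2+V_j)/2&3t\end{pmatrix}.
\]
Along any curve $x(t)$,
\begin{equation}\label{kernel}
\frac{d\Phi_j}{dt}=3\begin{pmatrix}t^2&t\\t&1\end{pmatrix}+\begin{pmatrix}V_j+tV_j'-U_j'&V_j'/2\\V_j'/2&0\end{pmatrix}.
\end{equation}
The first summand is semidefinite, and its kernel is spanned by $v(t)$. On that kernel,
\begin{equation}\label{onkernel}
v(t)^T\frac{d\Phi_j}{dt}\,v(t)=V_j-U_j' .
\end{equation}
Let $\Omega_j$ be the constant symmetric matrix with $v(\theta)^T\Omega_jv(\theta)=(\theta-\alpha_j)(\beta_j-\theta)$.

The unknowns are $g_0,\ldots,g_n$ and one multiplier $h_j$ for each $j$. Substitute
\begin{equation}\label{pin}
t=2z+(1-z^2)g_0,\qquad x_k=(1-z^2)g_k\quad(1\le k\le n).
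\end{equation}
The values of $\Phi_j(t,x)$ at $z=\pm1$ do not depend on $g$. Hence $\Phi_j(t,x)=c_0+c_1z+(1-z^2)G_j(z,g)$ with constant rational matrices $c_0,c_1$ and a matrix $G_j$ over $\mathbb Q[z,g]$. The polynomial matrix $\Psi_j=c_1-2zG_j$ thus equals $\cJ[\Phi_j(t,x)]$ for every $g\in\cR^{n+1}$. Likewise $\cJ t=2-2zg_0$. The instance consists of the conditions
\begin{equation}\label{posinst}
\re(2-2zg_0)>0,\qquad \re h_j>0,\qquad \re(\Psi_j-h_j\Omega_j)\succ0 .
\end{equation}

\noindent{\bf 4.} Suppose that Eq. (\ref{posinst}) has a solution. By (a), $t(z)$ is an increasing diffeomorphism from $(-1,1)$ onto $(-2,2)$, so we may regard $x$ as a smooth real function of $t$. Fix $\theta\in[\alpha_j,\beta_j]$. On $\TT$,
\[
\re\cJ\big[v(\theta)^T\Phi_jv(\theta)\big]>(\theta-\alpha_j)(\beta_j-\theta)\re h_j\ge0 .
\]
By (a) again, $v(\theta)^T\Phi_jv(\theta)$ has positive derivative with respect to $t$. Evaluating this derivative at $t=\theta$ and using Eq. (\ref{onkernel}), we get Eq. (\ref{curve}) at the point $\theta$.

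\noindent{\bf 5.} Conversely, let $x$ solve the CURVE instance. Extend it to a $C^1$ curve on $[-2,2]$ that vanishes at both ends. The inequalities are strict and are imposed on compact sets, so by $C^1$ approximation we may take $x$ to be a polynomial with $x(\pm2)=0$.

For each $t\in[-2,2]$ there is a number $u>0$ with
\begin{equation}\label{multiplier}
V_j-U_j'-u\,(t-\alpha_j)(\beta_j-t)>0 .
\end{equation}
A small $u$ works in $[\alpha_j,\beta_j]$, and a large one works outside it. The condition is convex in $u$ and open in $(t,u)$. A partition of unity and the Weierstrass theorem therefore give a polynomial $s_j$ such that $s_j'>0$ and $u=s_j'(t)$ satisfies Eq. (\ref{multiplier}) throughout $[-2,2]$.

Now multiply $x_1$ by $\epsilon>0$. By Step 1, this multiplies $U_j$ and $V_j$ by $\epsilon$. For the rescaled curve put $F_j(t)=\Phi_j(t,x(t))-\epsilon s_j(t)\Omega_j$. By Eqs. (\ref{kernel}) and (\ref{onkernel}),
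\[
F_j'(t)=3\begin{pmatrix}t^2&t\\t&1\end{pmatrix}+\epsilon\,\Xi_j(t),
\]
where $\Xi_j$ does not depend on $\epsilon$ and $v(t)^T\Xi_j(t)v(t)>0$. The determinant of this matrix is $3\epsilon\,v(t)^T\Xi_j(t)v(t)+O(\epsilon^2)$, and its lower right entry is $3+O(\epsilon)$. So $F_j'\succ0$ on $[-2,2]$ for small $\epsilon$.

Apply (b) to the $F_j$, the $\epsilon s_j$ and the identity function. The resulting polynomials $t(z)$ and $x_k(t(z))$ have the form of Eq. (\ref{pin}). With $h_j=\cJ(\epsilon s_j\circ t)$ we have $\Psi_j-h_j\Omega_j=\cJ(F_j\circ t)$, and Eq. (\ref{posinst}) holds.
\end{IEEEproof}

\begin{lemma}\label{h10-curve}
Hilbert's tenth problem reduces to CURVE.
\end{lemma}

\begin{IEEEproof}
Let $p\in\mathbb Z[y_1,\ldots,y_\nu]$ have degree $d\ge1$. Let $\|p\|$ be the sum of the absolute values of its coefficients, and put $K=100\cdot2^dd\,\|p\|$. The coordinates of the curve are $e$, $y_1,\ldots,y_\nu$, and $w_k,a_k,b_k$ for $0\le k\le\nu$. On $[0,1]$ we require
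\[
|e'|<e/2,\qquad|w_k'|<e,\qquad|a_k'+w_kb_k|<e,\qquad|b_k'-w_ka_k|<e .
\]
At $t=0$ and at $t=1$ we require $|a_k-1|<e$ and $|b_k|<e$. At $t=0$ we also require
\begin{gather*}
6<w_0<7,\qquad|w_k-y_kw_0|<e\quad(1\le k\le\nu),\\
|p(y)|<1/2,\qquad Ke\,(1+\|y\|^2)^d<1 .
\end{gather*}
Each condition amounts to one or two inequalities of the form of Eq. (\ref{curve}).

If $p(n_1,\ldots,n_\nu)=0$ in integers, set $n_0=1$. Then $y_k=n_k$, $w_k=2\pi n_k$, $a_k+\ii b_k=\exp(\ii w_kt)$ and a small positive constant $e$ form a solution.

Conversely, take a solution. Write $\eta=e(0)$, $y=y(0)$ and $R=(1+\|y\|^2)^{1/2}$. Then $0<e<2\eta$ on $[0,1]$, and $\eta R^{2d}<1/K$. The function $c_k=a_k+\ii b_k$ satisfies $|c_k'-\ii w_kc_k|<4\eta$. With $\varphi_k=\int_0^1w_k\,dt$, integration gives $|c_k(1)\exp(-\ii\varphi_k)-c_k(0)|<4\eta$. Both $c_k(0)$ and $c_k(1)$ are within $4\eta$ of $1$, so $|\exp(-\ii\varphi_k)-1|<12\eta$. Hence $\varphi_k$ is within $19\eta$ of $2\pi n_k$ for some integer $n_k$, and
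\[
|w_k(0)-2\pi n_k|<21\eta .
\]
Since $\eta<1/100$, we have $n_0=1$. For $k\ge1$ it follows that $2\pi|y_k-n_k|<21\eta|y_k|+22\eta$, and so $|y_k-n_k|<7\eta R<1$. On the segment from $y$ to $n=(n_1,\ldots,n_\nu)$, every coordinate has modulus at most $2R$. Therefore
\[
|p(n)-p(y)|\le7\eta R\cdot d\,\|p\|\,(2R)^{d-1}<1/2 .
\]
The integer $p(n)$ has modulus less than $1$, so it is zero.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{main}]
Apply Lemmas \ref{h10-curve}, \ref{curve-pos}, \ref{pos-multi} and \ref{multi-mu} in this order. From an integer polynomial $p$ they compute $r,P_1,P_2,P_3$ such that Eq. (\ref{musyn}) is solvable for $\mathbf\Delta_r$ if and only if $p$ has an integer zero. The latter question is undecidable \cite{M93}.
\end{IEEEproof}

\medskip
\noindent{\bf Remarks:}
\begin{enumerate}
\item The matrix sizes and degrees in the construction are bounded in terms of $\nu$ and $d$ alone. This includes the exponent $\Lambda$, which depends only on $m$ and on the matrices $A_j\in\{0,I,\diag(1,0)\}$. Since $\nu$ and $d$ may be fixed, the problem is undecidable for plants of some fixed size and order.

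\item Solvable instances can be recognized by trying each controller order in turn and applying \cite{T51}. If some computable function of the plant data bounded the least order of a solution, this search would decide the problem. So there is no such bound.

\item For the structure $\mathbf\Delta_r$, $\mu(M)$ is the infimum of $\|WMW^{-1}\|$ over the invertible $W$ that commute with $\mathbf\Delta_r$ \cite{PD93}. Theorem \ref{main} therefore also applies when $\mu$ is replaced by this upper bound, which is the quantity that $D$--$K$ iteration tries to reduce.

\item The last three lemmas show that it is undecidable whether one controller can stabilize finitely many plants and meet an $H_\infty$ bound on each. Indeed, a model with $D_j=0$ forces the controller to be stable, and a small solution stabilizes every model by the small gain theorem. Only two different maps $D_j$ from control to measurement occur.
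\end{enumerate}

\section{Undecidability of Robust $H_\infty$ Control of a Matrix Segment}

In this section the uncertainty is a single real parameter that enters the state matrix affinely. Given rational matrices $F_0,F_1,G_1,G_2,E_1,E_2$, consider the plants
\begin{equation}\label{segment}
\begin{aligned}
\xi(k+1)&=\big((1-\theta)F_0+\theta F_1\big)\xi(k)+G_1w(k)+G_2u(k),\\
v(k)&=E_1\xi(k),\qquad y(k)=E_2\xi(k),
\end{aligned}
\end{equation}
where $\theta\in[0,1]$ is constant. The SEGMENT-$H_\infty$ problem asks whether there is a real, causal, finite-dimensional, linear time-invariant controller from $y$ to $u$ such that, for every $\theta$, the closed-loop state matrix is Schur stable and the $H_\infty$ norm from $w$ to $v$ is less than $1$.

\begin{theorem}\label{segthm}
SEGMENT-$H_\infty$ is undecidable, even when $w$ and $v$ are two-dimensional and every matrix of the segment is nilpotent.
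\end{theorem}

\begin{IEEEproof}

\noindent{\bf 1.} Start with a MULTI-MODEL instance produced by Lemma \ref{pos-multi}, with models $0,\ldots,m$, and put $L=2m+2$. We first insert delays. In Step 2 of that lemma, replace $D$ by $z^LD$. For a chain of length $l$, replace the entry $b(z)$ of $B_G$ by $z^{-L(l-1)}b(z)$. This preserves Eq. (\ref{lft}), the nilpotency of $DY$ and $YD$, and the norms of $D$ and $B_G$ on $\TT$. Steps 4 and 5 of that lemma thus apply unchanged. The new instance has the same answer and is shrinkable. Its $B_j$ are Laurent polynomials in $z$, and all its $D_j$ are divisible by $z^L$.

\noindent{\bf 2.} Put $\theta_j=j/m$. Let $\ell_j\in\mathbb Q[\theta]$ be the polynomial of degree at most $2m+1$ that equals $1$ at $\theta_j$, vanishes at the other nodes, and has zero derivative at every node. Use these $\ell_j$ to define $A,B,C,D$ and $S$ as in Lemma \ref{multi-mu}. Compute an integer $\Lambda>\max_{[0,1]}\|A''\|$, and set
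\[
a(\theta)=\Big(1-\prod_{j=0}^m(\theta-\theta_j)^2\Big)^{\Lambda(2m)^{2m}} .
\]
Then $a(\theta_j)=1$. If $\theta_j$ is a node nearest to $\theta\in[0,1]$, all other nodes are at distance at least $1/(2m)$ from $\theta$. Hence
\begin{equation}\label{peak}
0\le a(\theta)\le\exp\big(-\Lambda(\theta-\theta_j)^2\big).
\end{equation}

\noindent{\bf 3.} Choose an integer $K$ so large that every monomial $z^l\theta^k$ in
\[
\Pi(z,\theta)=\begin{pmatrix}z^{2K}aA&z^KaB\\ z^KC&D\end{pmatrix}
\]
has $l>k$. The block $D$ has this property because $L>2m+1$. Realize each monomial of each entry by its own shift register with $l$ cells. Give gain $\theta$ to $k$ of the $l-1$ links between the cells, and gain $1$ to the others. The corresponding input feeds the first cell, and the last cell feeds the corresponding output with the coefficient of the monomial. This is a plant of the form of Eq. (\ref{segment}), with nilpotent state matrix and transfer matrix $\Pi$.

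\noindent{\bf 4.} Consider a controller with state matrix $F_c$ and transfer matrix $Q$. The closed-loop transfer matrix is $z^{2K}aS$, and the closed-loop state matrix $F_{cl}$ satisfies
\begin{equation}\label{charpoly}
\det(I-zF_{cl})=\det(I-zF_c)\,\det\big(I-D(z,\theta)Q(z)\big).
\end{equation}
Suppose that the controller solves SEGMENT-$H_\infty$. At a node with $D_j=0$, Eq. (\ref{charpoly}) shows that $F_c$ is Schur stable, so $Q$ has entries in $\cR$. At every node, it then shows that $I-D_jQ$ is nonsingular on $\TT$, and the norm bound is Eq. (\ref{spec}). So $Q$ solves the MULTI-MODEL instance.

Conversely, take a solution $Q$ of that instance so small that $\|DQ\|<1$ on $\DD\times[0,1]$ and $\|\partial_\theta^2S\|\le\Lambda$ on $\TT\times[0,1]$. By Eq. (\ref{charpoly}), a minimal realization of $Q$ stabilizes every plant of the segment. Taylor's formula at a nearest node gives $\|S\|<1+\Lambda(\theta-\theta_j)^2$ on $\TT$. By Eq. (\ref{peak}), the closed-loop norm is less than $1$.

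The two instances have the same answer, and the theorem follows from Lemmas \ref{pos-multi}, \ref{curve-pos} and \ref{h10-curve}.
\end{IEEEproof}

\medskip
\noindent{\bf Remark:} Both theorems use a norm bound on a $2\times2$ channel. It carries the matrix inequality in Eq. (\ref{posinst}), and it controls the imaginary parts of the copying errors in Eq. (\ref{s2}). Our argument therefore does not settle the decidability of three related problems that have no such channel: robust stabilization under purely real uncertainty, simultaneous stabilization of finitely many plants \cite{BG93}, and the spectral Nevanlinna--Pick problem \cite{BFT91}, \cite{AY00}.

\begin{thebibliography}{99}

\bibitem{AY00} J. Agler, N. J. Young, ``The two-point spectral Nevanlinna--Pick problem,'' {\it Integral Equations and Operator Theory,} vol. 37, pp. 375--385, 2000.

\bibitem{ACNT26} A. A. Ahmadi, A. Chaudhry, I. Narang, Y. Tang, ``Complexity of output feedback stabilization,'' arXiv:2609.20636, 2026.

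\bibitem{BFT91} H. Bercovici, C. Foias, A. Tannenbaum, ``A spectral commutant lifting theorem,'' {\it Transactions of the American Mathematical Society,} vol. 325, pp. 741--763, 1991.

\bibitem{BG93} V. Blondel, M. Gevers, ``Simultaneous stabilizability of three linear systems is rationally undecidable,'' {\it Mathematics of Control, Signals, and Systems,} vol. 6, pp. 135--145, 1993.

\bibitem{BT00} V. D. Blondel, J. N. Tsitsiklis, ``A survey of computational complexity results in systems and control,'' {\it Automatica,} vol. 36, pp. 1249--1274, 2000.

\bibitem{D82} J. C. Doyle, ``Analysis of feedback systems with structured uncertainties,'' {\it IEE Proceedings, Part D,} vol. 129, pp. 242--250, 1982.

\bibitem{D85} J. C. Doyle, ``Structured uncertainty in control system design,'' {\it Proceedings of the 24th IEEE Conference on Decision and Control,} 1985.

\bibitem{DGKF89} J. C. Doyle, K. Glover, P. P. Khargonekar, B. A. Francis, ``State-space solutions to standard $H_2$ and $H_\infty$ control problems,'' {\it IEEE Transactions on Automatic Control,} vol. 34, pp. 831--847, 1989.

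\bibitem{GO09} L. Gurvits, A. Olshevsky, ``On the NP-hardness of checking matrix polytope stability and continuous-time switching stability,'' {\it IEEE Transactions on Automatic Control,} vol. 54, pp. 337--341, 2009.

\bibitem{K26} M. Korda, ``Lyapunov stability of polynomial vector fields is undecidable,'' arXiv:2609.22058, 2026.

\bibitem{Liu26} Z. Liu, ``Computational complexity of static output feedback stabilization,'' arXiv:2610.00390, 2026.

\bibitem{L26} J. L\"ofberg, ``Static output-feedback stabilization is NP-hard,'' arXiv:2609.16886, 2026.

\bibitem{M93} Yu. V. Matiyasevich, {\it Hilbert's Tenth Problem,} MIT Press, 1993.

\bibitem{PD93} A. Packard, J. C. Doyle, ``The complex structured singular value,'' {\it Automatica,} vol. 29, pp. 71--109, 1993.

\bibitem{RM94} A. Rantzer, A. Megretski, ``A convex parameterization of robustly stabilizing controllers,'' {\it IEEE Transactions on Automatic Control,} vol. 39, pp. 1802--1808, 1994.

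\bibitem{R68} D. Richardson, ``Some undecidable problems involving elementary functions of a real variable,'' {\it Journal of Symbolic Logic,} vol. 33, pp. 514--520, 1968.

\bibitem{R32} W. Rogosinski, ``\"Uber positive harmonische Entwicklungen und typisch-reelle Potenzreihen,'' {\it Mathematische Zeitschrift,} vol. 35, pp. 93--121, 1932.

\bibitem{S82} M. G. Safonov, ``Stability margins of diagonally perturbed multivariable feedback systems,'' {\it IEE Proceedings, Part D,} vol. 129, pp. 251--256, 1982.

\bibitem{SLL26} I. O. Shevchenko, J. Liu, X. Liu, ``Global asymptotic stability of homogeneous polynomial vector fields is undecidable,'' arXiv:2610.12434, 2026.

\bibitem{T51} A. Tarski, {\it A Decision Method for Elementary Algebra and Geometry,} University of California Press, 1951.

\bibitem{TO98} O. Toker, H. \"Ozbay, ``On the complexity of purely complex $\mu$ computation and related problems in multidimensional systems,'' {\it IEEE Transactions on Automatic Control,} vol. 43, pp. 409--414, 1998.

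\bibitem{V79} L. G. Valiant, ``Completeness classes in algebra,'' {\it Proceedings of the 11th ACM Symposium on Theory of Computing,} pp. 249--261, 1979.

\bibitem{Y12} N. J. Young, ``Some analysable instances of $\mu$-synthesis,'' in {\it Mathematical Methods in Systems, Optimization, and Control,} Operator Theory: Advances and Applications, vol. 222, Birkh\"auser, 2012.

\end{thebibliography}
\end{document}
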